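# Moduli of perverse sheaves as moduli of local systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective variety and $\Lambda\subset T^*X$ any closed conic Lagrangian subvariety. We construct a smooth affine surface $S$ and an exact, fully faithful functor of geometric origin from perverse sheaves with microsupport in $\Lambda$ to local systems on $S$. Its image is closed under subquotients and extensions. It identifies the moduli stack of these perverse sheaves with a union of connected components of the stack of local systems on $S$. We deduce that every irreducible component of the stack of perverse sheaves contains a point of Hodge type, and that simple perverse sheaves without self-extensions are integral.

**Contents**

1. Introduction
2. Discriminants and their leaves
3. A vanishing theorem for discriminant complements
4. Level sets of the discriminants
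5. From perverse sheaves to local systems
6. The essential image
7. The morphism of moduli stacks
8. Some consequences

## 1 Introduction

We study the moduli of perverse sheaves, or equivalently of regular holonomic $\mathcal D$-modules, on a smooth complex projective variety $X$. The characteristic variety is required to lie in a given closed conic Lagrangian $\Lambda\subset T^*X$, whose singularities are arbitrary. After a projective embedding, this covers every projective variety with a Whitney stratification.

For local systems there is a rich theory. Simpson [Si] constructed and compared the Betti and de Rham moduli on a projective variety. Nitsure [N1] constructed the moduli of logarithmic connections needed for open varieties. Non-abelian Hodge theory was carried over to open varieties by Simpson, Mochizuki and others. Using it, Bakker, Brunebarbe and Tsimerman [BBT] showed that every irreducible component of the stack of local systems contains a variation of Hodge structure. Esnault and Groechenig [EG] proved the integrality of cohomologically rigid local systems.

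Much less is known for perverse sheaves. Nitsure and Sabbah [NS] built de Rham and Betti moduli, and a Riemann–Hilbert morphism between them, for singularities along a smooth divisor. They left arbitrary singularities to a sequel, and Nitsure [N2, N3] went on to treat normal crossings. For arbitrary singularities, the literature known to us concerns the Betti side. Gelfand, MacPherson and Vilonen [GMV] described the category by a quiver with relations. Haine, Porta and Teyssier [HPT] constructed an intrinsic moduli stack, and Lampetti [La] its good moduli space.

We show that the general case is a case of local systems. For each $(X,\Lambda)$ there is a smooth affine surface $S$ such that the perverse sheaves with microsupport in $\Lambda$ form a Serre subcategory of the local systems on $S$. More precisely, over any field $k$ of characteristic different from $2$, they are the representations of $\pi_1(S)$ annihilated by an ideal $I\subset k[\pi_1(S)]$ with $I^2=I$ (Theorem 6.6). Their moduli stack is therefore open and closed in the stack of local systems on $S$ (Theorem 7.2). The functor and its inverse are built from direct and inverse images, so theorems about local systems can be transported along them.

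The functor takes a perverse sheaf to the anti-invariant part of its cohomology on a variable double cover of $X\times\mathbb P^1$. Transforms of this kind are familiar from Brylinski's Radon transform [Br], Katz's middle convolution [Ka], and the cyclic covers of Carlson and Toledo [CT]; see also [Cy]. The new point is that the parameter space can be chosen so that the resulting local systems have no morphisms, subobjects or deformations other than those coming from $X$. We take a common level set of all the discriminants attached to $\Lambda$.

In section 2 we study these discriminants, and show that they are locally trivial along large linear families.

In section 3 we deduce a vanishing theorem for local systems on their complements. It is a twisted relative of the stability results of Vakil–Wood [VW] and Tommasi [To]. In section 4 we pass to a level set by means of the Mellin transform of Gabber and Loeser [GL].

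In section 5 we define the functor and prove that it is bijective on $\mathrm{Hom}$ and $\mathrm{Ext}^1$. In section 6 we determine its image.

In section 7 we treat families. Section 8 contains the applications: a Riemann–Hilbert morphism, the existence of Hodge points, integrality, and a universality property of fundamental groups of affine surfaces.

**Conventions.** The variety $X$ is connected of dimension $n$, and $\Lambda$ is nonempty. The coefficient field $k$ has characteristic different from $2$. We write $\mathcal P_\Lambda$ for the abelian category of perverse complexes on $X$ with microsupport in $\Lambda$. Their stalks may have infinite dimension, so they are weakly constructible in the sense of [KS]. We use the standard theory of such complexes from [KS, Chapters VIII and X] and [Sch]. In particular, Morse groups at generic conormal vectors are exact functors, and they detect both perversity and microsupport.

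## 2 Discriminants and their leaves

Put $M=X\times\mathbb P^1$, with projection $a:M\to X$. Let $\Lambda'\subset T^*M$ be the product of $\Lambda$ with the zero section of $T^*\mathbb P^1$. Its irreducible components $\Lambda'_1,\dots,\Lambda'_r$ are the closures of the conormal bundles of smooth subvarieties $Z_i\subset M$. Because of the factor $\mathbb P^1$, each $Z_i$ has positive dimension.

Let $L$ be a line bundle on $M$ and $W=H^0(M,L)$. As $\Lambda'$ is conic, it defines a closed subvariety
$$\Lambda'\otimes L\subset\Omega^1_M\otimes L\subset J^1L$$
of codimension $\dim M+1$ in the bundle of $1$-jets.

**Definition 2.1** The *singular scheme* of $f\in W$ is $C_f=(j^1f)^{-1}(\Lambda'\otimes L)$. Its points are the *singular points* of $f$: the points $w$ with $f(w)=0$ and $df(w)\in\Lambda'$. Such a point has *type* $i$ if $df(w)\in\Lambda'_i$. It is *nondegenerate* if moreover $\Lambda'$ coincides with $T^*_{Z_i}M$ near $df(w)$, and $f|_{Z_i}$ has a nondegenerate critical point at $w$.

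**Remark 2.2** Let $w$ be a nondegenerate singular point of $f$, and trivialize $L$ near $w$. The sections near $f$ with a singular point near $w$ form the zero locus of the critical value on $Z_i$. The differential of this function at $f$ is $s\mapsto s(w)$.

**Definition 2.3** We call $L$ *$K$-separating* if $W\to H^0(L|_\Gamma)$ is onto for every finite subscheme $\Gamma$ of length at most $K$. We write $W(-\Gamma)$ for the kernel of this map. A *slice* is an affine subspace
$$A=\{f\in W: f|_\Gamma=\alpha\},$$
and its *length* is that of $\Gamma$. Let $\Delta_{i,A}$ be the closure of the set of $f\in A$ having a singular point of type $i$ outside $\Gamma$. Put $U_A=A\setminus\bigcup_i\Delta_{i,A}$.

All sufficiently high powers of an ample bundle are $K$-separating.

**Lemma 2.4** *Given $c$ and $e$, there are $K$ and $\ell$ such that the following holds whenever $L$ is $K$-separating.*

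*(1) For a slice $A$ of length at most $c$, the $\Delta_{i,A}$ are distinct irreducible hypersurfaces. A general member of $\Delta_{i,A}$ has exactly one singular point outside $\Gamma$, and that point is nondegenerate of type $i$.*

*(2) The sections whose singular scheme is infinite or has length greater than $\ell$ form a closed subset of $W$ of codimension at least $e$.*

**Proof** (1) Consider the pairs $(w,f)$ with $f\in A$ and $w\notin\Gamma$ a singular point of type $i$. They form an affine bundle over an open subset of $\Lambda'_i\otimes L$. This bundle is irreducible of dimension $\dim A-1$, and its general point is nondegenerate. The same count shows that sections with two singular points outside $\Gamma$ have codimension at least $2$. Now apply Remark 2.2.

(2) We follow Tougeron's argument for infinite codimension [Tou]. Whether $C_f$ has length greater than $\mu$ at a point depends only on the $(\mu+1)$-jet of $f$ there. This condition defines a closed subset $\Sigma_\mu\subset J^{\mu+1}L$. It is invariant under multiplication by units, so its codimension does not depend on $L$.

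Every jet has a representative with finite singular scheme. Indeed, by (1), a general section of a sufficiently ample bundle with the given jet has no singular point elsewhere. Hence for $\mu'\gg\mu$ the set $\Sigma_{\mu'}$ contains no irreducible component of the inverse image of $\Sigma_\mu$. It follows that $\operatorname{codim}\Sigma_\mu\to\infty$.

Choose $\mu$ with $\operatorname{codim}\Sigma_\mu\ge e+\dim M$. For large $K$, the sections having some jet in $\Sigma_\mu$ have codimension at least $e$. So do those with at least $e$ singular points. Take $\ell=e\mu$. Closedness follows from semicontinuity. ∎

### *Leaves*

Fix $c$ and $\ell$. In the rest of this section $L$ is $K$-separating, with $K$ large in terms of $c$ and $\ell$, and $A$ is a slice of length at most $c$. Put
$$B=\{(f,\lambda)\in W\times\mathbb C: f|_\Gamma=\lambda\alpha\},\qquad \bar A=\mathbb P(B)\supset A.$$
Let $D_0$ be the hyperplane $\lambda=0$, and let $D_i$ be the closure of $\Delta_{i,A}$ for $i\ge1$. We use the same letters for the cones over these divisors in $B$. Let $\bar A_\ell\subset\bar A$ be the open set where $C_f$ has length at most $\ell$.

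Take $[f:\lambda]\in\bar A_\ell$ with $C=C_f$ nonempty. Define $\Gamma'$ by the ideal $I_\Gamma^2I_C^3$, and put $A'=f+W(-\Gamma')$. This is a slice whose length is bounded in terms of $c$ and $\ell$.

**Lemma 2.5** *Near $\Gamma'\times A'$, the universal singular scheme in $M\times A'$ equals $C\times A'$. Consequently $U_{A'}=\{g\in A':C_g=C\}$, and $0\notin A'$.*

**Proof** The $1$-jet of an element of $W(-\Gamma')$ has coefficients in $I_\Gamma I_C^2$. So the points of $\Gamma\setminus C$ remain nonsingular. Along $C\times A'$, the ideal $\mathcal I$ of the universal singular scheme satisfies $\mathcal I+I_C^2=I_C$, and Nakayama's lemma gives $\mathcal I=I_C$. The remainder of the universal singular scheme is therefore closed, and its image in $A'$ is $\bigcup\Delta_{i,A'}$. Finally, $C_0$ is a union of fibres of $a$ and has no isolated point, so $0\notin A'$. ∎

**Definition 2.6** The map $g\mapsto[g:\lambda]$ embeds $U_{A'}$ in $\bar A_\ell$. Its image is the *leaf* through $[f:\lambda]$.

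The leaves partition the part of $\bar A_\ell$ where $C_f\neq\emptyset$. This part contains $D_i\cap\bar A_\ell$ for $i\geq1$.

**Lemma 2.7** *Let $\mathcal G$ be a constructible sheaf on $\bar A_\ell$. Suppose it vanishes outside a constructible set of dimension at most $\sigma$ which is a union of leaves. If $H^j_c(O,\mathcal G)=0$ for every leaf $O$ and all $j>2\dim O-m$, then $H^j_c(\bar A_\ell,\mathcal G)=0$ for $j>2\sigma-m$.*

**Proof** Stratify by the length of $C_f$. On each reduced stratum, $f\mapsto C_f$ is a morphism to a Hilbert scheme. Stratify the Hilbert scheme so that $\Gamma'$ varies flatly. We obtain a finite filtration of $\bar A_\ell$ by closed subsets. On each successive difference with $C_f\ne\emptyset$, we have the morphism
$$\varphi:[f:\lambda]\longmapsto\bigl(C_f,\,[f|_{\Gamma'}:\lambda]\bigr)$$
to a projective bundle. Its nonempty fibres are leaves, all of the same dimension $d'$. The complex $R\varphi_!\mathcal G$ lies in degrees at most $2d'-m$, and its support has dimension at most $\sigma-d'$. The lemma follows. ∎

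The next lemma constructs logarithmic vector fields, in the sense of K. Saito [SaK], which are tangent to a leaf.

**Lemma 2.8 (Local triviality)** *Let $A'$ and $\lambda$ be as above, let $g\in A'$, and put $b=(g,\lambda)$.*

*(1) Suppose $g\in U_{A'}$ and $s\in W(-\Gamma')$. There is a holomorphic vector field on $B$ near $b$ which is tangent to $D_0,\dots,D_r$ and equals $(s,0)$ along $A'\times\{\lambda\}$. In particular, a leaf which meets $D_i$ lies in $D_i$.*

*(2) Suppose $g$ is general in $\Delta_{i,A'}$. Then $b$ has a neighbourhood $\mathbb D\times\Omega$ in $B$, with $\mathbb D$ a disc, having the following properties. The hypersurface $\{0\}\times\Omega$ is a branch of $D_i$. Every other branch of $\bigcup D_j$ is a product with $\mathbb D$. The disc through $b$ lies in $A'\times\{\lambda\}$ and is transversal to $\Delta_{i,A'}$.*

**Proof** In both cases $C_g$ is finite. Over a small analytic neighbourhood of $b$, let $\mathcal C$ be the part of the universal singular scheme lying near $C$. It is finite over that neighbourhood. Let $\mathcal M$ be the direct image of $I_\Gamma L\otimes\mathcal O_{\mathcal C}$. Its fibre at $b$ is $H^0(I_\Gamma L/I_\Gamma I_CL)$. So evaluation is surjective near $b$, and we have an exact sequence
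$$0\to\mathcal N\to\mathcal O_B\otimes W(-\Gamma)\to\mathcal M\to0 .$$

By Lemma 2.5, the restriction of $\mathcal M$ to $A'\times\{\lambda\}$ is constant, and every $s\in W(-\Gamma')$ maps to zero in it. Restriction is right exact, so $s$ is the restriction of a local section $v$ of $\mathcal N$. Regard $v$ as a vector field on $B$. It is tangent to $D_0$.

Take a branch of some $D_j$ with $j\ge1$. A general point of it has a unique singular point $z$ outside $\Gamma$, and the tangent hyperplane there consists of the sections vanishing at $z$. If $z$ belongs to $\mathcal C$, the value of $v$ vanishes at $z$, so $v$ is tangent to the branch. In case (1) this applies to all branches.

In case (2) there is one further branch, coming from the nondegenerate singular point $w\notin\Gamma'$ of $g$. Choose $s$ with $s(w)\neq0$. Then $v$ is transversal to that branch and tangent to the others. Its flow gives the product decomposition. ∎

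## 3 A vanishing theorem for discriminant complements

We write $L_x^\times=L_x\setminus\{0\}$. Local systems in this section have finite rank.

**Theorem 3.1** *Given $m$ and $c$, there is a number $K$, independent of $k$, with the following property. Let $L$ be $K$-separating, and let $A$ be a slice of length at most $c$ and dimension $d$.*

*(a) Let $E$ be a local system on $U_A$ whose monodromy around some $\Delta_{i,A}$ does not have the eigenvalue $1$. Then $H^j_c(U_A,E)=0$ for $j>2d-m$.*

*(b) Let $\mathbf x$ be a set of one or two points outside $\Gamma$, and let $\chi$ be a nontrivial rank one local system on $\prod_{x\in\mathbf x}L_x^\times$. Pull it back to $A^\circ=\{f\in A: f(x)\neq0\text{ for all }x\in\mathbf x\}$. Then $H^j_c(U_A\cap A^\circ,\chi)=0$ for $j>2d-m$.*

**Proof** We use induction on $m$, for all $c$ at once. The case $m=0$ is clear. Apply Lemma 2.4 with $e=c+m+1$. It gives an $\ell$ such that $\bar A\setminus\bar A_\ell$ has codimension at least $m+1$. The slices $A'$ attached to the leaves have bounded length. Take $K$ so large that section 2 applies, that $d\ge m$, and that the theorem holds with $m-1$ for all these $A'$.

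(a) We may assume $i=1$. Consider the open immersions
$$U_A\xrightarrow{\ \kappa\ }\bar A\setminus D_1\xrightarrow{\ \iota\ }\bar A$$
and put $F=R\iota_*\kappa_!E$. Since $\bar A\setminus D_1$ is affine, Artin's theorem gives $H^j(\bar A,F)=0$ for $j>d$. There is an exact sequence
$$H^{j-1}(D_1,F)\to H^j_c(U_A,E)\to H^j(\bar A,F).$$
Put $\mathcal G^s=\mathcal H^s(F)|_{D_1}$. It is enough to prove that $H^t(D_1,\mathcal G^s)=0$ for $s+t\ge2d-m$.

As $\iota$ is affine, the support of $\mathcal H^s(F)$ has dimension at most $d-s$. The hypothesis on $E$ says that $F$ vanishes at a general point of $D_1$. Thus
$$\dim\operatorname{supp}\mathcal G^s\le d-\max(s,2).$$

Pull $F$ back to $B\setminus\{0\}$. The flows in Lemma 2.8(1) preserve all the divisors, so $F$ is locally constant along their orbits. Hence the restriction of $\mathcal G^s$ to a leaf is locally constant in every direction, and is a local system.

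Lemma 2.8(2) computes its monodromy around $\Delta_{1,A'}$. This is induced by the automorphism of $E$ given by a loop in $\mathbb D\setminus\{0\}$, and that loop is a meridian of $\Delta_{1,A}$. The automorphism minus the identity is invertible on $E$, so the same holds on $\mathcal G^s$. The inductive hypothesis therefore applies on every leaf.

By Lemma 2.7, $H^t_c(\bar A_\ell,\mathcal G^s)$ can be nonzero only if
$$s+t\le s+2d-2\max(s,2)-(m-1)\le2d-m-1 .$$
Outside $\bar A_\ell$, the support of $\mathcal G^s$ has dimension at most $d-\max(s,m+1)$. So that part also contributes only when $s+t\le2d-m-1$. This proves (a).

(b) The variety $A^\circ$ is the product of an affine space with $\prod L_x^\times$, so $H^*_c(A^\circ,\chi)=0$. It is enough to show that $H^t_c(A^\circ\setminus U_A,\chi)=0$ for $t\ge2d-m$. The part outside $\bar A_\ell$ is too small to contribute.

Within $\bar A_\ell$, the hypersurface $A\setminus U_A$ is a union of leaves. If one of them meets $A^\circ$, then $\mathbf x$ is disjoint from its $\Gamma'$, and the inductive hypothesis applies to it. Lemma 2.7, applied to the extension of $\chi$ by zero, gives vanishing for $t>2(d-1)-(m-1)$. ∎

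## 4 Level sets of the discriminants

We now make our choices. Put
$$m=3n+2r+4,\qquad c=(3r+1)\tbinom{n+3}{2}.$$
Choose an ample bundle $H$ on $M$ whose degree on the fibres of $a$ is a power of $2$. Take it so positive that $L=H^2$ is very ample, is $c$-separating, and satisfies Lemma 2.4(1) and Theorem 3.1 for these values.

Write $\Delta_i$ and $U$ for the discriminants and their complement in the slice $W$. Let $\delta_i$ be an irreducible homogeneous equation of $\Delta_i$, and put
$$\delta=(\delta_1,\dots,\delta_r):U\to G=(\mathbb C^*)^r .$$

**Remark 4.1** By Lemma 2.4(1), we can prescribe the $2$-jets of a section at up to $3r+1$ points and ask that it have no singular points elsewhere. If all its singular points are nondegenerate, then $\bigcup\Delta_i$ has normal crossings there, with one branch for each singular point.

Taking one singular point of each type, we find a point of $W$ where $\delta_1,\dots,\delta_r$ vanish and are part of a coordinate system. Given $x\in M$, we can also arrange that the section vanishes at $x$ without being singular there. Then $f\mapsto f(x)$ is one more coordinate.

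In particular $\delta$ is dominant.

**Definition 4.2** Let $Y=\delta^{-1}(t)$, where $t$ lies in a dense Zariski open set $G^\circ\subset G$ over which $\delta$ is smooth and is a topological fibre bundle.

Thus $Y$ is smooth and affine. For a set $\mathbf x$ of at most two points of $M$, let $U_{\mathbf x}\subset U$ and $Y_{\mathbf x}\subset Y$ be the open subsets where $f(x)\neq0$ for all $x\in\mathbf x$. The map $\delta$ and the evaluations give a morphism to a torus,
$$u:U_{\mathbf x}\to G_{\mathbf x}=G\times\prod_{x\in\mathbf x}L_x^\times .$$
In the rest of this section we may and do assume that $k$ is algebraically closed.

**Lemma 4.3** *If $\rho$ is a nontrivial rank one local system on $G_{\mathbf x}$, then $H^j(U_{\mathbf x},u^*\rho)=0$ for $j<m$.*

**Proof** By Poincaré duality we must show that cohomology with compact supports vanishes above degree $2\dim W-m$. If $\rho$ is trivial on $G$, this is Theorem 3.1(b).

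Otherwise $\rho$ is nontrivial on some factor of $G$, say the $i$-th. The fibres of $U_{\mathbf x}\to\prod L_x^\times$ are the varieties $U_A$ for slices with $\Gamma=\mathbf x$. By Remark 2.2, $\delta_i|_A$ vanishes simply along $\Delta_{i,A}$. Apply Theorem 3.1(a) to the fibres, and then the Leray spectral sequence with compact supports. ∎

### *The Mellin transform*

Let $G'$ be a torus and $\mathbb L$ its tautological local system of $k[\pi_1G']$-modules. For a constructible complex $K$ with finite-dimensional stalks, put $\operatorname{Mel}K=R\Gamma(G',K\otimes\mathbb L)$. This is a bounded coherent complex over $k[\pi_1G']$, whose derived fibre at a character $\rho$ is $R\Gamma(G',K\otimes\rho)$. We use the following theorem: *if $K$ is perverse, then $\operatorname{Mel}K$ is concentrated in degree $0$.* It is [GL, Theorem 3.4.1], in the form proved for any field in [LMW, §3.1].

**Lemma 4.4** *Suppose that $H^j(G',K\otimes\rho)=0$ for all $\rho\neq1$ and $j<m$. Then, for $j<m$, the perverse sheaf ${}^p\mathcal H^jK$ is a successive extension of constant ones. If the vanishing also holds for $\rho=1$, then ${}^p\mathcal H^jK=0$ for $j<m$.*

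**Proof** We first recall why $\operatorname{Mel}K=0$ implies $K=0$. On $\mathbb C^*$ we may assume that $K$ is perverse. Its Euler characteristic is zero, so it is a shifted local system. If it were nonzero, some twist of it would have a section. In higher dimension, let $p$ forget one coordinate. By induction $Rp_*(K\otimes\rho)=0$ for all $\rho$. By the case of $\mathbb C^*$, the $!$-restriction of $K$ to every fibre of $p$ is then zero.

Now localize at $\rho$ and represent $\operatorname{Mel}K$ by a minimal free complex. The hypothesis at $\rho$ says that this complex starts in degree at least $m$. So, for $j<m$, the module $\operatorname{Mel}({}^p\mathcal H^jK)=H^j(\operatorname{Mel}K)$ is supported at $1$, or is zero under the stronger hypothesis.

Let $Q$ be a simple constituent of ${}^p\mathcal H^jK$. Then $\operatorname{Mel}Q$ is a nonzero module of finite length supported at $1$. Its top $\operatorname{Tor}$ with the residue field is nonzero, which means that $H^{-\dim G'}(G',Q)\neq0$. Hence $Q$ is constant. ∎

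Let $\varepsilon_x$ be the rank one local system on $L_x^\times$ with monodromy $-1$.

**Proposition 4.5** *(1) The variety $Y$ is connected and $H^1(Y,k)=0$.*

*(2) For every $x\in M$, the evaluation $Y_x\to L_x^\times$ induces isomorphisms on $H^0$ and $H^1$.*

*(3) For all $x\neq y$ in $M$, we have $H^j(Y_{x,y},\varepsilon_x\boxtimes\varepsilon_y)=0$ for $j<3n+4$.*

**Proof** For (3), let $K$ be the direct image of $\varepsilon_x\boxtimes\varepsilon_y$ under $U_{x,y}\to G$. Lemmas 4.3 and 4.4 show that $K\in{}^pD^{\ge m}$, so its costalk at $t$ lies in degrees at least $m$. Since $Y$ is smooth of codimension $r$, this costalk is $R\Gamma(Y_{x,y},\varepsilon_x\boxtimes\varepsilon_y)[-2r]$.

For (1) and (2), let $\mathbf x$ be empty or a single point, and put $K=Ru_*k$. By the same lemmas, ${}^p\tau_{<m}K$ has unipotent local systems as cohomology sheaves. It agrees with $K$ in ordinary degrees $0$ and $1$.

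In characteristic zero, the monodromy of $R^0u_*k$ is both unipotent and a permutation representation, so it is trivial. As $U_{\mathbf x}$ is connected, the general fibre of $u$ is connected. Therefore $R^0u_*k=k$ in every characteristic.

The group $H_1(U_{\mathbf x},\mathbb Z)$ is free on the meridians, so $u^*$ is bijective on $H^1$. Remark 4.1 gives a compact torus in $U_{\mathbf x}$ which maps to $G_{\mathbf x}$ by a homotopy equivalence. So $u^*$ is injective on $H^2$. The Leray spectral sequence now shows that $R^1u_*k$ has no nonzero global section. Being unipotent, it is zero.

Let $i$ be the inclusion of $\{t\}\times\prod L_x^\times$ in $G_{\mathbf x}$. The direct image of $k$ from $Y_{\mathbf x}$ is $i^!K[2r]$. The part ${}^p\tau_{\ge m}K$ contributes to it only in degrees at least $m-2r-1\ge3$. On the other part, $i^![2r]$ is ordinary restriction. So this direct image has $\mathcal H^0=k$ and $\mathcal H^1=0$, which proves (1) and (2). ∎

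## 5 From perverse sheaves to local systems

Over the set $\{(z,f):f(z)\neq0\}\subset M\times W$, the square roots of $f(z)$ in $H_z$ form a double cover. Let $\mathcal L$ be its sign local system, extended by zero to $M\times W$.

**Definition 5.1** For $P\in\mathcal P_\Lambda$, put
$$\Phi(P)=R\,\mathrm{pr}_{W*}\bigl(\mathrm{pr}_M^*a^*P[1]\otimes\mathcal L\bigr),\qquad T(P)=\Phi(P)|_Y .$$

Up to the shift, the stalk at $f$ is the anti-invariant part of the cohomology of $P$ on the double cover of $M$ branched along $f=0$.

Let $\mathcal Y=\{(z,f)\in M\times Y:f(z)\neq0\}$, with projections $p:\mathcal Y\to X$ and $q:\mathcal Y\to Y$.

**Lemma 5.2** *(1) A nonzero covector at $f$ in the microsupport of $\Phi(P)$ is a multiple of $s\mapsto s(w)$ for some singular point $w$ of $f$.*

*(2) The complex $\Phi(P)|_U$ is a local system in degree $0$, and it depends exactly on $P$.*

*(3) We have $T(P)=Rq_!(p^*P\otimes\mathcal L)[1]=Rq_*(p^*P\otimes\mathcal L)[1]$.*

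**Proof** The divisor $f(z)=0$ in $M\times W$ is smooth, with conormal direction $(df(z),\mathrm{ev}_z)$. It is non-characteristic for the inverse image of $P$, whose microsupport lies in $\Lambda'\times0$. The estimates [KS, 5.4.14 and 5.4.4] for tensor products and proper direct images give (1). In particular, $\Phi(P)$ has locally constant cohomology on $U$.

If $f\in U$ and $f(z)=0$, then $df(z)\notin\Lambda'$. So near the support of $P$, the divisor remains smooth and non-characteristic after restriction to $M\times Y$ or to $M\times\{f\}$. The monodromy of $\mathcal L$ around it is $-1$. By [KS, 5.4.14], the extension by zero and the direct image across it agree. This proves (3).

It also shows that $\Phi(P)_f$ is both the cohomology and the cohomology with compact supports of a perverse complex on the affine variety $M\setminus\{f=0\}$. By Artin vanishing [KS, 10.3.8] it lies in degree $0$. This proves (2). ∎

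Put $d=\dim Y$. The map $p$ is smooth of relative dimension $d+1$. Hence the functor $Rq_*(p^*(-)\otimes\mathcal L)[1]$ has the left adjoint
$$T^\flat(V)=Rp_!(q^*V\otimes\mathcal L)[2d+1].$$

**Proposition 5.3** *For $P,Q\in\mathcal P_\Lambda$, the functor $T$ induces bijections*
$$\operatorname{Hom}(P,Q)\to\operatorname{Hom}(TP,TQ),\qquad\operatorname{Ext}^1(P,Q)\to\operatorname{Ext}^1(TP,TQ).$$
*The complex $T^\flat TP$ lies in ${}^pD^{\le0}$, and the counit identifies ${}^p\mathcal H^0(T^\flat TP)$ with $P$.*

**Proof** By Lemma 5.2(3) and base change, $T^\flat TP$ is a direct image with compact supports from $\mathcal Y\times_Y\mathcal Y$. Restrict to the diagonal, where $\mathcal L\otimes\mathcal L$ is trivial, and then apply the trace map of $p$. This gives a natural morphism
$$e_P:T^\flat TP\longrightarrow P\otimes Rp_!k[2d+2]\longrightarrow P .$$
We claim that the homotopy fibres of both arrows lie in ${}^pD^{\le-2}$.

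The first fibre is the contribution of the complement of the diagonal. Over a point $(z,z')$ of $M\times M$ with $z\neq z'$, we integrate $\varepsilon_z\boxtimes\varepsilon_{z'}$ over $Y_{z,z'}$. By Proposition 4.5(3) and duality, the result lies in degrees at most $2d-3n-4$. The complex $P$ lies in degrees at most $0$, and the fibres of the second projection $M\times M\to X$ have dimension $n+2$. So the first fibre lies in ordinary degrees at most
$$(2d-3n-4)+(2n+4)-(2d+2)=-n-2 .$$
It therefore belongs to ${}^pD^{\le-2}$.

For the second arrow, let $L^\times$ be the complement of the zero section in $L$. Evaluation $\mathcal Y\to L^\times$ is a map of varieties smooth over $M$. It induces a map between their complexes of fibrewise homology. By Proposition 4.5(2), this map is bijective on $H_0$ and $H_1$, and the target has no higher homology. So its fibre lies in degrees at most $-2$. This remains true after applying $Ra_![2]$.

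Thus the fibres of $p$ have the same $H_0$ and $H_1$ as the fibres of $L^\times\to X$. The latter are connected, and their fundamental group is cyclic of order a power of $2$. Hence the fibre of the trace map $Rp_!k[2d+2]\to k$ lies in degrees at most $-2$. Its tensor product with $P$ satisfies the support conditions for ${}^pD^{\le-2}$. The claim is proved.

It follows that composition with $e_P$ gives bijections
$$\operatorname{Hom}(P,Q[j])\to\operatorname{Hom}(T^\flat TP,Q[j])=\operatorname{Hom}(TP,TQ[j]),\qquad j=0,1.$$
In particular $TP=0$ implies $P=0$, so the exact functor $T$ is faithful.

It remains to compare $e_P$ with the counit. The counit equals $\theta_Pe_P$ for a unique endomorphism $\theta_P$ of $P$, and $\theta_P$ is natural in $P$. Faithfulness of $T$ says that every $\theta_P$ is an epimorphism. On $\ker\theta_P$, the endomorphism $\theta$ is then both zero and an epimorphism, so this kernel vanishes. Thus $\theta_P$ is invertible, and the proposition follows. ∎

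## 6 The essential image

We first work on $U$, and then descend to $Y$. We choose a base point in $Y$ and identify local systems with modules over group algebras.

### *Local systems on $U$*

**Lemma 6.1** *Every local subsystem of $\Phi(P)|_U$ is $\Phi(P')|_U$ for a subobject $P'\subset P$.*

**Proof** Embed $(L^{-1})^\times$ in $W^*$ as the punctured cone over $M$. Let $b:(L^{-1})^\times\to X$ be the projection. Let $\eta$ be the sign local system of the double cover $(H^{-1})^\times\to(L^{-1})^\times$. Let $\tilde P$ be the extension by zero of $b^*P[2]\otimes\eta$ to $W^*$.

Since $\eta$ has no cohomology on the punctured lines, $\tilde P$ is also the direct image. So it is perverse, and it has no nonzero subobject or quotient supported at the origin.

Every subobject of $b^*P[2]$ is $b^*P'[2]$ for some $P'\subset P$ (compare [BBD, 4.2.6]). Indeed, its microsupport lies in that of $b^*P$, so it is locally an inverse image. The resulting local subobjects of $P$ agree because $b$ is a fibre bundle with connected fibres. It follows that the subobjects of $\tilde P$ are exactly the $\tilde P'$.

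The Fourier–Sato transform of $\tilde P$ is $\Phi(P)$. To see this, integrate $\eta$ with compact supports over $\{v\in(L_z^{-1})^\times:\operatorname{Re}\langle v,f\rangle\le0\}$. The result is zero if $f(z)=0$. Otherwise it is the stalk of $\eta$ at $-f(z)^{-1}$, placed in degree $1$. So integration along the lines gives $\mathcal L[-1]$.

After a shift by $N=\dim W$, the Fourier–Sato transform is an equivalence between categories of conic perverse complexes [KS, 3.7.9 and 10.3.18]. Let $j:U\to W$ be the inclusion and $E\subset\Phi(P)|_U$ a local subsystem. The image of ${}^p\mathcal H^0(j_!E[N])\to\Phi(P)[N]$ is a conic subobject which restricts to $E[N]$. It is therefore $\Phi(P')[N]$ for some $P'\subset P$. ∎

Let $\mathcal A$ be the quotient of $k[\pi_1U]$ by the common annihilator of all the modules $\Phi(P)|_U$.

**Lemma 6.2** *The modules $\Phi(P)|_U$ are exactly the $\mathcal A$-modules.*

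**Proof** All objects of $\mathcal P_\Lambda$ are weakly constructible for one triangulation of $X$. Their stalks and Morse groups, and the stalks of $\Phi$ on $U$, are computed from cohomology on fixed subanalytic open sets. These functors therefore commute with products. Hence $\mathcal P_\Lambda$ has products, and $\Phi(-)|_U$ preserves them.

By Lemma 6.1, the class of modules $\Phi(P)|_U$ is also closed under submodules and quotients. By its definition, $\mathcal A$ embeds in a product of such modules. Every $\mathcal A$-module is a subquotient of a product of copies of $\mathcal A$. ∎

### *Meridians*

Using Remark 4.1, choose $f_0\in W$ with exactly $3r$ singular points, all nondegenerate, three of each type. The corresponding branches of the discriminant give commuting meridians $g_\alpha\in\pi_1U$. Put $u_\alpha=g_\alpha-1\in\mathcal A$.

**Lemma 6.3** *Let $\alpha\ne\beta$.*

*(1) We have $u_\alpha u_\beta=0$.*

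*(2) If $u_\alpha=u_\beta$ on an $\mathcal A$-module $V$, then $u_\alpha=0$ on $V$.*

**Proof** Let $V$ be the stalk of $\Phi(P)$ at a point of $U$ near $f_0$. By Lemma 5.2(1), near $f_0$ the microsupport of $\Phi(P)$ lies in the union of the zero section and the conormal bundles of the branches. So the vanishing cycles along each branch form a local system on the whole branch. It lies in degree $0$, because $\Phi(P)[N]$ is perverse. Call its stalk $V_\alpha$.

We have the Picard–Lefschetz factorization
$$u_\alpha:V\xrightarrow{\ \mathrm{can}_\alpha\ }V_\alpha\xrightarrow{\ \mathrm{var}_\alpha\ }V,$$
and $g_\beta$ acts trivially on $V_\alpha$. Hence $\mathrm{can}_\alpha u_\beta=0$, which gives (1).

For (2), it suffices to prove that $(\mathrm{can}_\alpha,\mathrm{can}_\beta):V\to V_\alpha\oplus V_\beta$ is onto. Given $v$, we can then choose $v'$ with $\mathrm{can}_\alpha v'=\mathrm{can}_\alpha v$ and $\mathrm{can}_\beta v'=0$. This gives $u_\alpha v=u_\alpha v'=u_\beta v'=0$.

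Let $f_1$ be a section near $f_0$ lying only on the branches $\alpha$ and $\beta$. Let $A$ be the slice of sections having the same $2$-jets as $f_1$ at its two singular points, and put $d_A=\dim A$. On $U_A$, the complex $\Phi(P)$ has locally constant cohomology in degrees $0$ and $1$. The stalk of $\mathcal H^1$ is the cokernel $E$ of $(\mathrm{can}_\alpha,\mathrm{can}_\beta)$.

A general point of $\Delta_{i,A}$ lies on a third branch, whose meridian acts trivially on $V_\alpha\oplus V_\beta$. Such meridians generate $\pi_1U_A$, so $\mathcal H^1$ is constant. Consequently
$$E=H_c^{2d_A+1}(U_A,\Phi(P)).$$

We compute this group by integrating first over $U_A$ and then over $M$. At either of the two singular points, $\mathcal L$ vanishes identically on $U_A$. At any other point of $M$, Theorem 3.1(b) shows that the first integration lies in degrees at most $2d_A-m$. Since $a^*P[1]$ lies in degrees at most $-1$, the total lies in degrees at most $2d_A-m+2n+1$. As $m>2n$, we get $E=0$. ∎

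Let $\pi'$ be the kernel of $\delta_*:\pi_1U\to\pi_1G=\mathbb Z^r$.

**Lemma 6.4** *The image of $\pi_1Y$ in $\pi_1U$ is $\pi'$.*

**Proof** This is the argument of Nori [No, Lemma 1.5]. By Remark 4.1 and the homogeneity of the $\delta_i$, every fibre of $\delta$ contains a point where $\delta$ is a submersion.

Put $U^\circ=\delta^{-1}(G^\circ)$. The group $\pi_1U^\circ$ maps onto $\pi_1U$. As $Y$ is connected, the quotient of $\pi_1U^\circ$ by the image of $\pi_1Y$ is $\pi_1G^\circ$. The kernel of $\pi_1G^\circ\to\pi_1G$ is normally generated by small loops around divisors. A local section of $\delta$ lifts each such loop to a loop which is contractible in $U$. The lemma follows. ∎

**Proposition 6.5** *The homomorphism $k[\pi_1Y]\to\mathcal A$ is surjective.*

**Proof** By Lemma 6.4, its image $\mathcal B$ is spanned by $\pi'$. Name the three meridians of type $i$ as $g_i,g_i',g_i''$, with corresponding elements $u_i,u'_i,u''_i$. All three meridians map to the $i$-th basis vector of $\mathbb Z^r$. Put
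$$b_i=g_i'(g_i'')^{-1}-1=(u_i'-u_i'')(g_i'')^{-1}\in\mathcal B .$$
By Lemma 6.3(1), $g_jb_i=b_i=b_ig_j$ for all $i$ and $j$.

Every element of $\pi_1U$ is the product of an element of $\pi'$ and a monomial in the $g_j^{\pm1}$, in either order. Hence the two-sided ideal $J$ of $\mathcal A$ generated by the $b_i$ is contained in $\mathcal B$.

On the module $\mathcal A/J$ we have $u_i'=u_i''$. Lemma 6.3(2) gives $u_i'\in J$. So $g_i'$ and its inverse lie in $1+J\subset\mathcal B$. Since $\pi'$ and the $g_i'$ generate $\pi_1U$, we get $\mathcal B=\mathcal A$. ∎

### *The main theorem*

Let $S$ be a general two-dimensional linear section of $Y\subset W$. It is a smooth connected affine surface. By the Lefschetz theorem for quasi-projective varieties [GM, II.1.2], the map $\pi_1S\to\pi_1Y$ is an isomorphism. We use it to identify local systems on $S$ with those on $Y$.

**Theorem 6.6** *Let $X$ be a smooth complex projective variety and $\Lambda\subset T^*X$ a closed conic Lagrangian subvariety. There is a smooth affine surface $S$ such that, for every field $k$ of characteristic different from $2$, the functor*
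$$T:\mathcal P_\Lambda\longrightarrow\{\text{local systems on }S\}$$
*has the following properties.*

*(1) It is exact and fully faithful.*

*(2) Its essential image is closed under subobjects, quotients and extensions.*

*(3) This image consists of the modules annihilated by a two-sided ideal $I\subset k[\pi_1S]$, and $I^2=I$.*

*(4) The stalks of $P$ are finite-dimensional if and only if $TP$ has finite rank.*

**Proof** Part (1) follows from Lemma 5.2 and Proposition 5.3. Let $I$ be the kernel of $k[\pi_1Y]\to\mathcal A$. By Lemma 6.2 and Proposition 6.5, the essential image consists of the modules annihilated by $I$. It is therefore closed under subobjects and quotients. It is closed under extensions by Proposition 5.3.

The module $k[\pi_1Y]/I^2$ is an extension of two modules annihilated by $I$. So it is annihilated by $I$, which gives $I=I^2$.

Part (4) holds because $T$ and its inverse ${}^p\mathcal H^0T^\flat$ preserve finite-dimensionality of stalks. ∎

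## 7 The morphism of moduli stacks

From now on $k=\mathbb C$. We use the notion of a flat family from [HPT], over ordinary schemes.

**Definition 7.1** Let $R$ be a commutative $\mathbb C$-algebra of finite type. A *family of perverse sheaves* over $R$ is a bounded complex $P$ of sheaves of $R$-modules on $X$ satisfying the following conditions.

(1) Its microsupport lies in $\Lambda$.

(2) Its cohomology sheaves have finitely generated stalks.

(3) The complex $P\otimes^L_RE$ is perverse for every $R$-module $E$.

Let $\mathfrak M_\Lambda$ be the stack of such families.

The stack of local systems of finite rank on $S$ is
$$\mathfrak{Loc}(S)=\coprod_\nu\,[\operatorname{Hom}(\pi_1S,GL_\nu)/GL_\nu].$$

**Theorem 7.2** *The functor $T$ defines an open and closed immersion $\mathfrak M_\Lambda\to\mathfrak{Loc}(S)$. In particular, the moduli space of semisimple perverse sheaves with a given characteristic cycle is, as a scheme, a union of connected components of a character variety of $S$.*

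**Proof** The functors $T$ and $T^\flat$, their adjunction, and perverse truncation all make sense for sheaves of $R$-modules. They commute with forgetting the action of $R$, and isomorphisms can be tested after forgetting it. So Proposition 5.3 and Theorem 6.6 show that $T$ and ${}^p\mathcal H^0T^\flat$ are inverse equivalences between the following two categories:

- perverse complexes of $R$-modules with microsupport in $\Lambda$;
- $R[\pi_1S]$-modules annihilated by $I$.

Both functors preserve finite generation of stalks over $R$.

The projection formula gives $T(P\otimes^L_RE)=TP\otimes^L_RE$. The perverse cohomology sheaves of $P\otimes_R^LE$ belong to $\mathcal P_\Lambda$, on which $T$ is exact and faithful. Therefore condition (3) holds if and only if $TP$ is flat over $R$. The same formula gives compatibility with base change.

Thus $\mathfrak M_\Lambda=\coprod_\nu[Z_\nu/GL_\nu]$. Here $Z_\nu\subset\operatorname{Hom}(\pi_1S,GL_\nu)$ is defined by the ideal $\mathfrak a$ generated by the matrix entries of the elements of $I$ in the universal representation. From $I^2=I$ we get $\mathfrak a^2=\mathfrak a$. In a noetherian commutative ring, such an ideal is generated by an idempotent. So $Z_\nu$ is open and closed.

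The Morse groups of a family are finitely generated projective $R$-modules, so the characteristic cycle is locally constant. By the index formula it determines $\nu$. The last assertion follows by taking invariant theory quotients. ∎

**Remark 7.3** The surface $S$ depends on choices. Theorem 7.2 concerns classical stacks, and we make no claim about the derived structures of [HPT].

## 8 Some consequences

### *The Riemann–Hilbert morphism*

Let $\bar S$ be a smooth projective compactification of $S$ with normal crossing boundary. As in [NS], a logarithmic connection has *good residual eigenvalues* if no two eigenvalues of its residue along a boundary component differ by a nonzero integer.

**Corollary 8.1** *In the algebraic stack of vector bundles on $\bar S$ with integrable logarithmic connection, those whose monodromy is annihilated by $I$ form a union $\mathfrak D_\Lambda$ of connected components. There is an analytic Riemann–Hilbert morphism $\mathfrak D_\Lambda\to\mathfrak M_\Lambda$. On the open substack with good residual eigenvalues, it is a surjective local isomorphism. Every point lying over a simple perverse sheaf is stable in the sense of [N1].*

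**Proof** Monodromy is an analytic morphism to $\mathfrak{Loc}(S)$. By Theorem 7.2, the inverse image of $\mathfrak M_\Lambda$ is open and closed analytically, and hence algebraically.

On the locus with good residual eigenvalues, monodromy is a surjective local isomorphism to $\mathfrak{Loc}(S)$. This is Deligne's construction [D1] with parameters; see [NS, §8] and [N2]. Finally, a logarithmic connection with irreducible monodromy has no proper nonzero saturated invariant subsheaf, so it is stable. ∎

These connections play, for arbitrary $\Lambda$, the role of the pre-$\mathcal D$-modules of [NS]. Unlike those, they live on an auxiliary variety.

### *Hodge points and integrality*

We say that a perverse sheaf is *of Hodge type* if it is a direct sum of intersection complexes of polarizable complex variations of Hodge structure with quasi-unipotent local monodromy.

**Corollary 8.2** *Every irreducible component of $\mathfrak M_\Lambda$ contains a point of Hodge type. In particular, every perverse sheaf on $X$ with finite-dimensional stalks deforms to one of Hodge type, with constant characteristic cycle.*

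**Proof** By Theorem 7.2, the component is an irreducible component of $\mathfrak{Loc}(Y)$. By [BBT], every such component contains a local system $V$ underlying a polarizable complex variation of Hodge structure with quasi-unipotent local monodromy. Write $V=TP$. Since $V$ is semisimple, so is $P$.

The sum $V\oplus\bar V$ comes from a real polarizable variation. So ${}^p\mathcal H^0T^\flat(V\oplus\bar V)$ underlies a real mixed Hodge module [SaM], and $P$ is a direct summand of it. Each simple constituent of $P$ is therefore the intersection complex of an irreducible summand of a polarizable variation. Such a summand itself underlies a polarizable complex variation [D2, 1.13]. ∎

**Corollary 8.3** *Let $P$ be a simple perverse sheaf on $X$ with finite-dimensional stalks and $\operatorname{Ext}^1(P,P)=0$. Then $P$ is of Hodge type, and it is defined over the ring of integers of a number field.*

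**Proof** Take for $\Lambda$ the microsupport of $P$. Then $V=TP$ is irreducible and $H^1(Y,\operatorname{End}V)=0$. So $V$ is the only point of its component. By Corollary 8.2 and its proof, $P$ is of Hodge type and $V$ has quasi-unipotent local monodromy. The determinant of $V$ has finite order by Proposition 4.5(1).

Esnault and Groechenig [EG, Theorem 1.1] prove that an irreducible, cohomologically rigid local system with finite determinant and quasi-unipotent local monodromy is defined over a ring of integers. Their rigidity condition is the vanishing of a subspace of $H^1(Y,\operatorname{End}V)$, so it holds here. Applying ${}^p\mathcal H^0T^\flat$ to an integral form of $V$ gives an integral form of $P$. ∎

### *Fundamental groups of affine surfaces*

Theorem 7.2 can also be read as a statement about the representations of $\pi_1S$.

**Corollary 8.4** *For every finitely presented group $\Pi$, there is a smooth affine surface $S$ such that the stack of finite-dimensional complex representations of $\Pi$ is an open substack of $\mathfrak{Loc}(S)$.*

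**Proof** Kapovich and Kollár [KK] construct a projective surface $Z$ with simple normal crossing singularities and $\pi_1Z\cong\Pi$. Embed it in a projective space $X$, and let $\Lambda$ be the microsupport of its constant sheaf. As $Z$ is a local complete intersection, $E[2]$ is perverse for every local system $E$ on $Z$.

These objects form an open substack of $\mathfrak M_\Lambda$. Indeed, the stalks of a family on the simplices of a finite triangulation of $Z$ are perfect complexes. It is an open condition that they be vector bundles in degree $-2$. It is a further open condition that the generization maps between them be isomorphisms. Now apply Theorem 7.2. ∎
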